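# Pseudorandom approximation of Gaussian maxima and of volumes of polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct explicit generators that fool every intersection of $m$ halfspaces in $\mathbb R^n$, with error $\varepsilon$, from a seed of length polylogarithmic in $m$, $n$ and $1/\varepsilon$. This is done for the standard Gaussian measure and for the uniform measure on the solid cube. In earlier constructions the seed length is polynomial either in $m$ or in $1/\varepsilon$. The starting point is an approximation theorem that compares a maximum of linear forms directly with its Gaussian analogue, with an exponentially small error and no condition on the forms. Its proof rests on a decomposition of a slightly perturbed polytope into low-dimensional pieces, and on an anti-concentration inequality that is relative to the measure of the polytope. As applications, Gaussian polytope probabilities, expected suprema of Gaussian processes, and volumes of polytopes in the cube are computed to inverse-polynomial accuracy in deterministic quasi-polynomial time.

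## 1. Introduction

How much randomness is needed to reproduce the law of a maximum of many linear forms? The event $\{\max_{j\le m}(\langle a_j,x\rangle-b_j)\le0\}$ is a polytope, so the question can be put as follows. Given a probability measure $\mu$ on $\mathbb R^n$, find an explicit map $G:\{0,1\}^s\to\mathbb R^n$ such that, for a uniformly distributed seed $S$,
$$
\sup_K\big|\mathbb P(G(S)\in K)-\mu(K)\big|\le\varepsilon, \tag{1}
$$
where $K$ ranges over all intersections of $m$ halfspaces. One then says that $G$ *fools* these sets with error $\varepsilon$. Enumerating the seeds gives a deterministic estimate of $\mu(K)$, so the aim is to make $s$ small.

A random sample shows that $s=O(\log(mn/\varepsilon))$ is possible without explicitness. For one halfspace, explicit generators come close to this [8, 16]. For many halfspaces there are two lines of work.

The first treats the $m$ forms jointly. Gopalan, O'Donnell, Wu and Zuckerman [9] obtained $s=O((m\log(m/\varepsilon)+\log n)\log(m/\varepsilon))$ for a wide class of product measures. This is good in $\varepsilon$ but linear in $m$.

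The second relies on central limit theorems for polytopes. Harsha, Klivans and Meka [11] obtained $s=\mathrm{poly}(\log m,1/\varepsilon)\log n$ in Gaussian space. Chattopadhyay, De and Servedio [4] improved this to $O(\log n)+\mathrm{poly}(\log m,1/\varepsilon)$. After [23], O'Donnell, Servedio and Tan [22] reached $\mathrm{poly}(\log m,1/\varepsilon)\log n$ on the Boolean cube, and hence, through binary expansions, on the solid cube. These bounds are good in $m$ but polynomial in $1/\varepsilon$. Sharper limit theorems do not remove the defect: even the recent Berry–Esseen bounds for arbitrary covariance [2, 6, 17] require of order $\varepsilon^{-2}$ summands. To our knowledge it has remained open, for each of these measures, whether the seed can be polylogarithmic in $m$ and $1/\varepsilon$ simultaneously.

We show that it can, for the Gaussian measure and for the solid cube (Propositions 3.1 and 3.2). The Boolean cube is not covered.

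The approach resembles the direct method of Chernozhukov, Chetverikov and Kato [5]. They approximate a maximum without approximating the underlying vector. After smoothing, the error in a Taylor expansion becomes an average of terms that each involve only a few of the forms. The weights in this average have bounded total mass, so the number of forms enters only through its logarithm. This is the right point of view for (1), since a vector generated from a short seed is far from Gaussian as a whole.

In [5] the weights are the Gibbs weights of the smooth maximum $\beta^{-1}\log\sum_je^{\beta x_j}$. Its bias is of order $\beta^{-1}\log m$, which forces $\beta\gtrsim1/\varepsilon$. We use a recursive decomposition of the polytope (Lemma 4.1), whose error decreases geometrically with the depth. The decomposition is driven by a relative anti-concentration inequality (Theorem 5.1). These two statements are the new ingredients.

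Several ideas are borrowed. The geometrically weighted sum in Theorem 2.1, and the hybrid argument for it, are those used by Kane [13] for quadratic threshold functions. Replacing a small part of the randomness at a time goes back to Ajtai and Wigderson [1]; see also [10]. Lemma 4.1 plays the part that Håstad's switching lemma [12] plays for Boolean formulas. The closest predecessors of Theorem 5.1 that we know are Nazarov's bound on the Gaussian surface area of polytopes [20, 15] and the bound of De, Nadimpalli and Servedio [7] on their rate of growth under dilation. Both are absolute bounds, and give little information when the polytope has very small measure.

### 1.1. Organization

Section 2 states the approximation theorem and Section 3 its applications. Section 4 proves a one-step replacement inequality, using the anti-concentration inequality established in Section 5. Section 6 completes the proof of the approximation theorem. The remaining proofs are in the Appendix.

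### 1.2. Notation

An *$m$-polytope* is an intersection of at most $m$ halfspaces, each open or closed; it need not be bounded. We write $|\cdot|$ for the Euclidean norm, $\Pi_W$ for the orthogonal projection onto a subspace $W$, and $\Phi$ for the standard normal distribution function, applied coordinatewise to vectors. The letters $Z,Z',Z''$ denote independent standard Gaussian vectors in $\mathbb R^n$, independent of everything else. Constants $c,C,c_0,c_1,\dots$ are positive and universal.

A random vector is *Gaussian to order $k$* if all its mixed moments of total degree at most $k$ agree with those of $Z$. A vector with $k$-wise independent standard normal coordinates is an example. A probability measure is *regular* if it has a density $e^{-V}$ with $V\in C^2$ and $\frac12I\preceq\nabla^2V\preceq2I$. A generator is *explicit* if it runs in time polynomial in $n$ and its seed length.

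## 2. Abstract approximation theorem

Fix an integer $q\ge2$. Let $Y_1,\dots,Y_\ell$ be independent random vectors in $\mathbb R^n$, and put
$$
X=\sum_{i=1}^{\ell}\alpha(1-\alpha^2)^{(i-1)/2}\,Y_i,\qquad \ell=\lceil2q/\alpha^2\rceil. \tag{2}
$$
Two conditions are imposed.

(A1) $\alpha=c_0q^{-4}$, where $c_0$ is a sufficiently small universal constant.

(A2) Each $Y_i$ is Gaussian to order $k=400q^3$.

**Theorem 2.1 (Pseudorandom approximation of Gaussian maxima).** *Under (A1) and (A2), for every $m\ge1$ and every $m$-polytope $K\subset\mathbb R^n$,*
$$
\big|\mathbb P(X\in K)-\mathbb P(Z\in K)\big|\le Cm\,e^{-q/2}.
$$

As in [5], Strassen's theorem turns such a comparison into a coupling.

**Corollary 2.1.** *Assume (A1) and (A2). Let $|a_j|\le1$ and $b_j\in\mathbb R$ for $j\le m$, and let $F(x)=\max_j(\langle a_j,x\rangle-b_j)$. For every $h>0$ there is, on an extension of the probability space, a random variable $\widetilde F\overset d=F(Z)$ such that*
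$$
\mathbb P\big(|F(X)-\widetilde F|>h\big)\le Cm\,e^{-q/2}\big(1+\sqrt q/h\big).
$$

**Remark 2.1 (Features of the bound).** The bound is non-asymptotic and does not involve $n$. The facets may be arbitrarily close to parallel or to linear dependence. Error $\varepsilon$ requires only $q=O(\log(m/\varepsilon))$, so both the number of summands and the number of matched moments are polylogarithmic in $m/\varepsilon$.

## 3. Applications

Throughout this section $m\ge2$ and $0<\varepsilon<1/2$.

### 3.1. Gaussian space

**Proposition 3.1 (Fooling Gaussian polytopes).** *There is an explicit generator satisfying (1) for the standard Gaussian measure, with seed length*
$$
O\big(\log^{12}(m/\varepsilon)\,\log(mn/\varepsilon)\big).
$$

**Corollary 3.1 (Deterministic computation).** *Given rational $a_1,\dots,a_m\in\mathbb R^n$ and $b_1,\dots,b_m$, one can deterministically compute*

*(i) $\mathbb P(\langle a_j,Z\rangle\le b_j\text{ for all }j)$ to within $\pm\varepsilon$, and*

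*(ii) $\mathbb E\max_j\langle a_j,Z\rangle$ to within a factor $1\pm\varepsilon$,*

*in time $\exp(O(\log^{13}(mn/\varepsilon)))$ times a polynomial in the input length.*

**Remark 3.1 (Comparison with earlier results).** For $m=n$ and $\varepsilon=1/n$, all the seed lengths for general polytopes quoted in the introduction are polynomial in $n$, whereas ours is polylogarithmic. For (ii), the deterministic scheme of Meka [19] takes time $\mathrm{poly}(n)\,m^{\widetilde O(1/\varepsilon^2)}$. It is faster than ours for fixed $\varepsilon$, but is exponential in $1/\varepsilon$.

### 3.2. The solid cube

**Proposition 3.2 (Fooling polytopes in the cube).** *There is an explicit generator satisfying (1) for the uniform measure on $[0,1]^n$, with seed length $O(\log^{23}(mn/\varepsilon))$.*

Thus a single explicit point set of quasi-polynomial size estimates $\mathrm{vol}(K\cap[0,1]^n)$ to within $\pm\varepsilon$ for every $m$-polytope $K$.

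**Remark 3.2 (What remains open).** The exponents have not been optimized, and we do not reach the non-explicit bound $O(\log(mn/\varepsilon))$. The errors for probabilities and volumes are additive. Theorem 5.1 is proved by a continuous change of variables, which is why the argument does not apply to $\{0,1\}^n$.

## 4. A replacement inequality for polytopes

The main step towards Theorem 2.1 is that a small Gaussian summand can be replaced by one with matching moments, at an exponentially small cost.

**Theorem 4.1 (Replacement inequality).** *Let $q\ge2$ be an integer with $2^q\ge m$, let $Y$ be Gaussian to order $k=400q^3$, and let $0<\alpha\le c_3q^{-4}$. For every $m$-polytope $K$,*
$$
\big|\mathbb P(Z+\alpha Y\in K)-\mathbb P(Z+\alpha Z'\in K)\big|\le4m\,2^{-q}.
$$

The proof uses the following decomposition. We write points of $\mathbb R^n\times\mathbb R^n$ as $(z,y)$.

**Lemma 4.1 (Decomposition into low-dimensional pieces).** *Let $\nu$ be a regular measure on $\mathbb R^n\times\mathbb R^n$ with mean zero. Let $q\ge2$ be an integer with $2^q\ge m$, let $0<\delta\le c_2q^{-4}$, and let $K$ be an $m$-polytope. There are a list $\mathcal Q$ of $4^q$-polytopes in $\mathbb R^n\times\mathbb R^n$ and a set $\mathcal V$ of unit vectors in $\mathbb R^n$, each of size at most $e^{2q^2}$, with the following properties.*

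*(a) For each $Q\in\mathcal Q$ there is a subspace $W_Q$ of dimension at most $400q^3$ such that the constraints of $Q$ depend on $y$ only through $\Pi_{W_Q}y$.*

*(b) If $|\langle v,y\rangle|\le8q$ for all $v\in\mathcal V$, then $\sum_{Q}1_Q(z,y)\le1\{z+\delta y\in K\}$.*

*(c) $\sum_Q\nu(Q)\ge\nu\{z+\delta y\in K\}-2^{1-q}$.*

*Proof.* Put $t=4q^2$ and $r=c_1/(t\log4^q)$, with $c_1$ from Theorem 5.1. With $c_2=c_1/100$ we have $8q\delta\le r/2$.

Call a polytope *adapted* to a subspace $W\subset\mathbb R^n$ if each of its constraints has the form
$$
\langle a,z\rangle+\delta\langle\theta a+w,y\rangle\le b,\qquad a\ne0,\quad\theta\in\{0,1\},\quad w\in W, \tag{3}
$$
possibly with strict inequality. We build a tree of pairs $(P,W)$ in which $P$ is adapted to $W$. The root is $P=\{z+\delta y\in K\}$ with $W=\{0\}$. A node is terminal if it has depth $q$ or if $\nu(P)<e^{-t}$. A node at depth $i$ will have at most $2^im\le4^q$ constraints and $\dim W\le100ti$.

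**Step 1: the piece attached to a node.** Let $(P,W)$ be non-terminal. Apply Theorem 5.1 to $P$ with $M=4^q$, obtaining a subspace $U$ of dimension at most $100t$. Let $U_1$ be its projection onto the first factor, and put $W'=W+U_1$.

To the constraint (3) associate $v=\theta(a-\Pi_{W'}a)$. Then
$$
|v|\le\operatorname{dist}(a,U_1)\le\operatorname{dist}\big((a,\delta(\theta a+w)),\,U\big). \tag{4}
$$
Define $Q$ by replacing each constraint (3) with
$$
\langle a,z\rangle+\delta\langle\theta a+w-v,y\rangle\le b-\tfrac r2|v|, \tag{5}
$$
keeping strict inequalities strict. Since $\theta a+w-v\in W'$, property (a) holds with $W_Q=W'$. Add $Q$ to $\mathcal Q$, and add $v/|v|$ to $\mathcal V$ for each nonzero $v$.

Let $E_P$ be the event that $|\langle v,y\rangle|\le8q|v|$ for all the vectors $v$ of this node. On $E_P$, the left sides of (3) and (5) differ by at most $r|v|/2$. This has two consequences.

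First, $Q\cap E_P\subset P$. Second, apart from a null set, $Q$ contains every point of $E_P$ that satisfies each constraint (3) with margin $r|v|$. By (4) and Theorem 5.1, the points with these margins have measure at least $\frac34\nu(P)$. By fact (F1) of Section 5, $\nu(E_P^c)\le2\cdot4^qe^{-16q^2}\le e^{-t}/4$. Hence
$$
\nu(P\setminus Q)\le\tfrac12\nu(P). \tag{6}
$$

**Step 2: the children.** Order the constraints of $Q$ and partition $P\setminus Q$ according to the first one that fails. Each part, possibly empty, is a polytope with at most twice as many constraints as $P$, and it is adapted to $W'$. These parts, paired with $W'$, are the children of $(P,W)$.

The tree has at most $2\cdot4^{q^2}\le e^{2q^2}$ nodes. There is one child for each constraint of a non-terminal node, so this bounds the sizes of both $\mathcal Q$ and $\mathcal V$.

**Step 3: summation.** At every non-terminal node,
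$$
1_P\le1_Q+\sum_{P'\text{ child of }P}1_{P'},
$$
with equality on $E_P$. Summing the equalities over the tree gives (b).

Summing the inequalities shows that $\nu(\text{root})-\sum_Q\nu(Q)$ is at most the total measure of the terminal nodes. By (6), those at depth $q$ contribute at most $2^{-q}$. The others contribute at most $e^{2q^2}e^{-t}\le2^{-q}$. This gives (c). ∎

*Proof of Theorem 4.1.* Choose $\delta$ so that $\alpha=\delta/(10\sqrt{1+0.99\delta^2})$. If $c_3$ is small, then $\delta\le c_2q^{-4}$. Put
$$
\xi=\frac{Y+\sqrt{99}\,Z''}{10},\qquad \xi^*=\frac{Z'+\sqrt{99}\,Z''}{10}.
$$
Then $\xi$ is Gaussian to order $k$, and $\xi^*$ is standard Gaussian. Moreover, $Z+\delta\xi$ has the law of $\sqrt{1+0.99\delta^2}\,(Z+\alpha Y)$, and likewise for $\xi^*$ and $Z'$. After rescaling $K$, it suffices to compare $Z+\delta\xi$ with $Z+\delta\xi^*$. Apply Lemma 4.1 with $\nu$ the standard Gaussian measure.

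**Step 1: Taylor expansion on one piece.** Fix $Q\in\mathcal Q$ and write $W=W_Q$. Let
$$
H(y)=\mathbb P\big((Z,(y+\sqrt{99}Z'')/10)\in Q\big).
$$
By (a), $H(y)=\mathbb Ef(\Pi_Wy/\sqrt{99}+\Pi_WZ'')$ for a function $f:W\to[0,1]$. Differentiate the Gaussian density, and use that the $k$th Hermite polynomial has $L^2$ norm $\sqrt{k!}$. This gives
$$
\Big|\frac{d^k}{du^k}H(uy)\Big|\le\sqrt{k!}\,\big(|\Pi_Wy|^2/99\big)^{k/2},\qquad u\in\mathbb R.
$$
So $H$ differs from its Taylor polynomial of degree $k-1$ at the origin by at most $(|\Pi_Wy|^2/99)^{k/2}/\sqrt{k!}$.

Since $k$ is even, this bound is itself a polynomial of degree $k$. Both polynomials therefore have the same expectation under $Y$ as under $Z'$. As $\dim W\le k$, we have $\mathbb E|\Pi_WZ'|^k\le(2k)^{k/2}$. Using $k!\ge(k/e)^k$,
$$
\big|\mathbb P((Z,\xi)\in Q)-\nu(Q)\big|\le2(2e/99)^{k/2}\le2e^{-k}. \tag{7}
$$

**Step 2: a lower bound.** For a unit vector $v$, Markov's inequality with the moment of order $16q^2\le k$ gives
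$$
\mathbb P(|\langle v,\xi\rangle|>8q)\le\Big(\frac{16q^2}{64q^2}\Big)^{8q^2}=4^{-8q^2}.
$$
By (b), (7) and (c),
$$
\begin{aligned}
\mathbb P(Z+\delta\xi\in K)&\ge\sum_Q\mathbb P((Z,\xi)\in Q)-|\mathcal Q|\,|\mathcal V|\,4^{-8q^2}\\
&\ge\mathbb P(Z+\delta\xi^*\in K)-2^{1-q}-2e^{2q^2-k}-e^{4q^2}4^{-8q^2}\\
&\ge\mathbb P(Z+\delta\xi^*\in K)-4\cdot2^{-q}.
\end{aligned}
$$

**Step 3: an upper bound.** Splitting according to the first violated constraint writes $K^c$ as a disjoint union of at most $m$ sets, each an $m$-polytope. Applying Step 2 to each of them gives the reverse inequality, with error $4m2^{-q}$. ∎

## 5. Inequalities for log-concave measures

We use four standard facts. In the first three, $\nu=e^{-V}dx$ is regular; see [3].

(F1) If $f$ is 1-Lipschitz, then $\nu\{f\ge\int f\,d\nu+u\}\le e^{-u^2/4}$ for $u\ge0$.

(F2) For every probability measure $\nu'$, the quadratic Wasserstein distance satisfies $W_2^2(\nu',\nu)\le4\,\mathrm{KL}(\nu'\|\nu)$.

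(F3) The covariance matrix of $\nu$ lies between $\frac12I$ and $2I$. Also $\int\nabla V\,\nabla V^{T}d\nu=\int\nabla^2V\,d\nu\preceq2I$.

(F4) Linear images of log-concave measures are log-concave. A log-concave density on $\mathbb R$ with variance $\sigma^2$ is bounded by $1/\sigma$ [18]. If it is supported on $[0,\infty)$, then its mean is at least $\sigma$ [14].

The next theorem says that most of a polytope lies well inside it, once a few directions are disregarded. Some directions must be disregarded, as a thin slab shows.

**Theorem 5.1 (Relative anti-concentration).** *Let $\nu$ be a regular measure on $\mathbb R^N$, let $M\ge2$ and $t\ge1$, and put $s_j(x)=b_j-\langle a_j,x\rangle$ for $j\le M$. Suppose that $P=\{s_j\ge0\text{ for all }j\}$ has $\nu(P)\ge e^{-t}$. Then there is a subspace $U$ with $\dim U\le100t$ such that*
$$
\nu\Big\{s_j\ge\frac{c_1\operatorname{dist}(a_j,U)}{t\log M}\text{ for all }j\Big\}\ge\frac34\,\nu(P).
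$$

*Proof.* **Step 1: the thin directions.** Let $\nu_P$ be $\nu$ conditioned on $P$, with mean $x_0$ and covariance matrix $\Sigma$. Let $\bar x$ be the mean of $\nu$. Since $\mathrm{KL}(\nu_P\|\nu)\le t$, (F2) gives $W_2^2(\nu_P,\nu)\le4t$.

Let $e_i$ be an orthonormal eigenbasis of $\Sigma$, with eigenvalues $\lambda_i$. Let $\sigma_i\ge2^{-1/2}$ be the standard deviation of $\langle e_i,x\rangle$ under $\nu$. Comparing means and standard deviations, coordinate by coordinate, in any coupling gives
$$
|x_0-\bar x|^2+\sum_i(\sigma_i-\sqrt{\lambda_i})^2\le4t .
$$
Hence $|x_0-\bar x|\le2\sqrt t$, and the span $U$ of the $e_i$ with $\lambda_i<1/4$ has dimension at most $100t$. Under $\nu_P$ the variable $s_j$ is nonnegative and log-concave, so by (F4),
$$
s_j(x_0)\ge\langle a_j,\Sigma a_j\rangle^{1/2}\ge\tfrac12\operatorname{dist}(a_j,U). \tag{8}
$$

**Step 2: a bound for all spans of the normals.** For a subspace $E$ of dimension $d$, put
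$$
f_E(x)=|\Pi_E(x-x_0)|+|\Pi_E\nabla V(x)|.
$$
This function is 3-Lipschitz, and by (F3) its mean is at most $2\sqrt{2d}+2\sqrt t$. By (F1), it exceeds its mean by more than $6\sqrt{d\log(2M)+t+5}$ with probability at most $(2M)^{-d}e^{-t-5}$.

At most $M^d$ subspaces of dimension $d$ are spanned by vectors $a_j$. So there is a set $G$ with $\nu(G^c)\le2e^{-t-5}\le0.014\,\nu(P)$ on which
$$
f_E(x)^2\le C_1(\dim E\cdot\log M+t)\quad\text{for all such }E. \tag{9}
$$
Here $C_1\ge1$ is universal.

**Step 3: scaling along normal rays.** Put $\rho=1/(40C_1\log M)$ and
$$
P_\rho=\{s_j\ge\rho s_j(x_0)\text{ for all }j\}.
$$
Let $\pi(x)$ be the point of $P_\rho$ nearest to $x$, and let $u(x)=x-\pi(x)$. Let $E(x)$ be the span of the normals of the constraints of $P_\rho$ that are active at $\pi(x)$, and let $d(x)=\dim E(x)$. Then $u(x)\in E(x)$.

For $\lambda>0$, define $T_\lambda x=\pi(x)+\lambda u(x)$. Since $\pi(T_\lambda x)=\pi(x)$, the map $T_\lambda$ is a bijection, with inverse $T_{1/\lambda}$. On each of the finitely many regions where the active set is constant, $\pi$ is the orthogonal projection onto an affine subspace of codimension $d(x)$. There $T_\lambda$ is affine with determinant $\lambda^{d(x)}$, as in the proof of Steiner's formula.

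Let $x\in P\cap G$, and abbreviate $u=u(x)$, $E=E(x)$, $d=d(x)$. The point $x-\rho(x-x_0)$ belongs to $P_\rho$. The variational inequality for the nearest point therefore gives
$$
\langle u,\;u-\rho(x-x_0)\rangle\le0.
$$
Since $u\in E$, it follows that $|u|\le\rho f_E(x)$. For $|\lambda-1|\le1$, we then obtain from $\nabla^2V\preceq2I$ and (9) that
$$
\begin{aligned}
V(T_\lambda x)-V(x)&\le|\lambda-1|\big(|\langle\nabla V(x),u\rangle|+|u|^2\big)\\
&\le2\rho|\lambda-1|f_E(x)^2\le|\lambda-1|\,\frac{d+t}{10}.
\end{aligned}
$$
Thus, for every Borel set $A\subset P\cap G$ and $0<\lambda\le2$,
$$
\nu(T_\lambda A)\ge\int_A\lambda^{d(x)}e^{-|\lambda-1|(d(x)+t)/10}\,d\nu(x). \tag{10}
$$

**Step 4: moving outwards, then inwards.** Take $\lambda=2$ in (10). The left side is at most 1, and $2e^{-1/10}\ge e^{1/2}$. Hence
$$
\nu\big(P\cap G\cap\{d>10t\}\big)\le e^{t/10-5t}\le0.021\,\nu(P).
$$
So the set $A=P\cap G\cap\{d\le10t\}$ has $\nu(A)\ge0.96\,\nu(P)$.

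Now take $\lambda=1-\vartheta$ with $\vartheta=1/(100t)$. On $A$, the integrand in (10) is at least $0.9\,e^{-0.011}$. Therefore $\nu(T_\lambda A)\ge\frac34\nu(P)$.

Every point of $T_\lambda A$ has the form $(1-\vartheta)x+\vartheta\pi(x)$ with $x\in P$. At such a point, by (8),
$$
s_j\ge\vartheta\rho\,s_j(x_0)\ge\tfrac12\vartheta\rho\operatorname{dist}(a_j,U).
$$
The theorem follows with $c_1=1/(8000C_1)$. ∎

## 6. Proof of Theorem 2.1

We first record how small perturbations are removed.

**Lemma 6.1.** *Suppose that every slab of width $h$ has $\mu$-measure at most $Dh$, and that $|\mathbb P(X'\in K)-\mu(K)|\le\eta$ for all $m$-polytopes $K$. Suppose also that*
$$
\mathbb P\big(\max_{j\le m}|\langle a_j,X-X'\rangle|>h\big)\le\eta'
$$
*for all unit vectors $a_1,\dots,a_m$. Then $|\mathbb P(X\in K)-\mu(K)|\le\eta+\eta'+Dmh$ for all $m$-polytopes $K$.*

*Proof.* Let $K^+$ and $K^-$ be obtained by moving each halfspace of $K$ outwards and inwards by $h$. Outside an event of probability $\eta'$, $X'\in K^-$ implies $X\in K$, and $X\in K$ implies $X'\in K^+$. Moreover $|\mu(K^\pm)-\mu(K)|\le Dmh$. ∎

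Now consider Theorem 2.1. We may assume $2^q\ge m$, since otherwise the bound is trivial. Let $X_i$ be the sum of the first $i$ terms of (2), and put
$$
\sigma_i=(1-\alpha^2)^{i/2},\qquad X^{(i)}=X_i+\sigma_iZ,\qquad\alpha'=\alpha/\sqrt{1-\alpha^2}.
$$
Then $X^{(0)}=Z$, and
$$
X^{(i)}=X_{i-1}+\sigma_i(Z+\alpha'Y_i),\qquad X^{(i-1)}\overset d=X_{i-1}+\sigma_i(Z+\alpha'Z'). \tag{11}
$$
Condition on $X_{i-1}$ and apply Theorem 4.1 to a translate and dilate of $K$. This is allowed when $c_0\le c_3/2$ and $c_0\le1$. Summing over $i$ gives
$$
|\mathbb P(X^{(\ell)}\in K)-\mathbb P(Z\in K)|\le4m\ell\,2^{-q}\le Cm\,e^{-q/2},
$$
because $\ell=O(q^9)$.

Finally, $X^{(\ell)}-X=\sigma_\ell Z$ with $\sigma_\ell\le e^{-q}$. Lemma 6.1, with $D=1$, $h=\sqrt{2q}\,e^{-q}$ and $\eta'=2me^{-q}$, completes the proof. ∎

## Appendix A. Additional proofs

### A.1. Proof of Corollary 2.1

The variable $F(Z)$ lies in the interval $I=[F(0)-\sqrt{2q},\,F(0)+\sqrt{2q}]$ except with probability at most $2me^{-q}$. Split $I$ into at most $1+2\sqrt{2q}/h$ intervals of length at most $h$. For each of these intervals, and for $I$ itself, the preimage under $F$ is a difference of two nested $m$-polytopes.

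For a Borel set $A$, let $A^h$ be its closed $h$-neighbourhood. The intervals that meet $A$ lie in $A^h$. So Theorem 2.1 gives
$$
\mathbb P(F(X)\in A)\le\mathbb P(F(Z)\in A^h)+Cm\,e^{-q/2}(1+\sqrt q/h).
$$
By Strassen's theorem, in the form of [5, Lemma 4.1], the validity of this inequality for all Borel sets $A$ is equivalent to the existence of the asserted coupling. ∎

### A.2. Proofs of Proposition 3.1 and Corollary 3.1

Take $q=\lceil C\log(m/\varepsilon)\rceil$ and $p=\lceil C'\log(mn/\varepsilon)\rceil$, with $C$ large and then $C'$ large.

Evaluating a random polynomial of degree less than $k$ over $\mathbb F_{2^p}$ at $n$ points produces, from $kp$ bits, $k$-wise independent uniform integers $J_1,\dots,J_n\in\{0,\dots,2^p-1\}$. Let $R_1,\dots,R_n$ be independent and uniform on $(0,1)$, and put
$$
Y(s)=\Phi^{-1}\big((J_s+R_s)2^{-p}\big),\qquad s\le n. \tag{12}
$$
The vector $Y$ is Gaussian to order $k$. Form $X$ from $\ell$ independent copies of $Y$, so that Theorem 2.1 applies.

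The generator outputs the vector $\widehat X$ obtained by replacing every $R_s$ with $1/2$ and computing each coordinate to accuracy $2^{-p}$. Since $(\Phi^{-1})'(u)\le C/\min(u,1-u)$,
$$
\mathbb P\big(|X-\widehat X|>C\ell\sqrt n\,2^{-p/2}\big)\le C\ell n\,2^{-p/2}. \tag{13}
$$
Lemma 6.1 shows that $\widehat X$ has error at most $\varepsilon$. The seed length is $\ell kp=O(q^{12}p)$. This proves Proposition 3.1, and enumerating the seeds proves Corollary 3.1(i).

For (ii), subtract $a_1$ from every $a_j$, which does not change the expectation. Unless all the vectors then vanish, rescale so that $1\le\max_j|a_j|\le2$. The maximum is nonnegative and has mean at least $(2\pi)^{-1/2}$. This mean equals $\int_0^\infty\mathbb P(\max_j\langle a_j,Z\rangle>u)\,du$.

Truncate the integral at $T=C\sqrt{\log(m/\varepsilon)}$. The integrand is monotone, so a Riemann sum of mesh $c\varepsilon$ has error at most $c\varepsilon$. Evaluate each term by (i), with accuracy $c\varepsilon/T$. ∎

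### A.3. Proof of Proposition 3.2

We use Nisan's theorem [21]. For $S\ge\max(p,\log_2n)$, there is an explicit generator with seed length $O(S\log n)$ and outputs $J_1,\dots,J_n\in\{0,1\}^p$. It fools, with error $2^{-S}$, every branching program that reads these blocks once, in order, and keeps $S$ bits of memory between blocks. By adding one common uniform string to all blocks modulo 2, we may assume that each $J_s$ is uniform.

Take $q=\lceil C\log(mn/\varepsilon)\rceil$, so that $m,n\le2^q$, and set
$$
B=8q,\qquad\kappa=c_4B^{-4},\qquad\alpha=c_5q^{-8},\qquad S=\lceil Cq^5\rceil,\qquad p=\lceil Cq\rceil .
$$
Here $c_4$ is small, and then $c_5$ is small. Define $Y$ by (12) from Nisan's blocks. Each coordinate of $Y$ is exactly standard normal. Define $X$ by (2) from independent copies of $Y$; now $\ell=O(q^{17})$. We show that $\Phi(X)$ fools $m$-polytopes.

The main claim is that, for $\|x\|_\infty\le B$, $0<\sigma\le1$ and every $m$-polytope $K$,
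$$
\big|\mathbb P\big(\Phi(x+\sigma(Z+\alpha'Y))\in K\big)-\mathbb P\big(\Phi(x+\sigma(Z+\alpha'Z'))\in K\big)\big|\le Cm2^{-q}. \tag{14}
$$

**Step 1: localization.** Write $Z=\sqrt{1-\kappa^2}\,Z''+\kappa z$, with $z$ an independent standard Gaussian vector. Condition on $Z''$. At a cost of $2ne^{-32q^2}$, we may assume $\|Z''\|_\infty\le B$. Put
$$
x'=x+\sigma\sqrt{1-\kappa^2}\,Z'',\qquad\sigma'=\sigma\kappa,\qquad\delta=\alpha'/\kappa\le c_2q^{-4},
$$
and
$$
\chi_s(u)=\frac{\Phi(x'_s+\sigma'u)-\Phi(x'_s)}{\sigma'\Phi'(x'_s)}.
$$
The two events in (14) take the form $\{(\chi_s(z_s+\delta y_s))_{s\le n}\in K'\}$, for an $m$-polytope $K'$, with $y=Y$ or $y=Z'$.

We have $\chi_s'(u)=\exp(-x'_s\sigma'u-\sigma'^2u^2/2)$ and $|x_s'|\le2B$. Hence $\chi_s(u)-u$ and its first four derivatives are $O(\kappa B^3)$ for $|u|\le4B$.

**Step 2: a regular measure.** Define a map of the plane by
$$
\Theta_s(u,u')=\Big(\chi_s(u),\ u'\int_0^1\chi_s'(u+\theta\delta u')\,d\theta\Big).
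$$
Its first component plus $\delta$ times its second equals $\chi_s(u+\delta u')$. On $[-2B,2B]^2$, the map $\Theta_s-\mathrm{id}$ has $C^3$ norm $O(\kappa B^3)$.

Multiply $\Theta_s-\mathrm{id}$ by a smooth cutoff that equals 1 on $[-B,B]^2$ and vanishes outside $[-2B,2B]^2$. This gives a diffeomorphism $\widetilde\Theta_s$, whose inverse $\Psi_s$ also differs from the identity by $O(\kappa B^3)$ in $C^3$ and equals it outside that square. The image of the planar Gaussian measure under $\widetilde\Theta_s$ has potential $\frac12|\Psi_s|^2-\log\det D\Psi_s$, up to a constant. Its Hessian is $I+O(\kappa B^4)$.

For small $c_4$, the product of these image measures is therefore regular. Let $\nu$ be this product, translated to have mean zero. Let $(\zeta,w)$ be the vector with coordinates $\widetilde\Theta_s(z_s,y_s)$, translated in the same way. It has law $\nu$ when $y=Z'$.

Let $\Omega=\{\|z\|_\infty\le B,\ \|y\|_\infty\le B\}$. For both choices of $y$, we have $\mathbb P(\Omega^c)\le4ne^{-32q^2}$. On $\Omega$:

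- $\zeta$ depends only on $z$;
- $w_s$ depends only on $(z_s,y_s)$, and $|w_s|\le CB$;
- the event of interest is $\{\zeta+\delta w\in K''\}$, for a translate $K''$ of $K'$.

Apply Lemma 4.1 to $\nu$ and $K''$.

**Step 3: fooling the pieces.** Fix $z$ and the variables $R_s$ in (12), and put $h=e^{-10q^2}$. For $Q\in\mathcal Q$, a branching program reading $J_1,\dots,J_n$ can check $\Omega$ and compute $\Pi_{W_Q}w$ to accuracy $h$. It does so by keeping $\dim W_Q\le400q^3$ rounded partial sums, each of $O(q^2)$ bits. This uses at most $S$ bits.

Normalize the constraints of $Q$ to have unit normals. Let the program accept if $\Omega$ holds and the computed point satisfies all these constraints with margin $2h$. Acceptance implies $(\zeta,w)\in Q$. Conversely, on $\Omega$, a true margin of $3h$ implies acceptance. By (F3) and (F4), the points of $Q$ with margin less than $3h$ have $\nu$-measure at most $C4^qh$. Thus, for $y=Y$,
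$$
\mathbb P\big((\zeta,w)\in Q,\ \Omega\big)\ge\nu(Q)-C4^qh-4ne^{-32q^2}-2^{-S}.
$$
Similarly, a program with one rounded partial sum, together with (F1), gives for $v\in\mathcal V$
$$
\mathbb P\big(|\langle v,w\rangle|>8q,\ \Omega\big)\le2e^{-49q^2/4}+2^{-S}.
$$
The first error is incurred at most $e^{2q^2}$ times and the second at most $e^{4q^2}$ times. By Lemma 4.1(b) and (c), the first probability in (14) is therefore at least the second minus $C2^{-q}$. Splitting $K^c$ into $m$-polytopes, as in Theorem 4.1, proves (14).

**Step 4: conclusion.** Each coordinate of $X_{i-1}$ is centered normal with variance at most 1. So $\|X_{i-1}\|_\infty\le B$ except with probability $2ne^{-32q^2}$. By (11) and (14), the vector $\Phi(X^{(\ell)})$ fools $m$-polytopes for the law of $\Phi(Z)$, which is uniform on the cube, with error $Cm\ell2^{-q}$.

The map $\Phi$ is 1-Lipschitz, and a slab of width $h'$ meets the cube in volume at most $\sqrt n\,h'$. Lemma 6.1 therefore removes the term $\sigma_\ell Z$, at a cost of $O(mnqe^{-q})$. By (13), it also allows us to replace $\Phi(X)$ with $\Phi(\widehat X)$, computed to accuracy $2^{-p}$.

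For large $C$ the total error is at most $\varepsilon$. The seed length is $O(\ell S\log n)=O(q^{23})$. ∎

## References

[1] M. Ajtai and A. Wigderson. Deterministic simulation of probabilistic constant depth circuits. *Advances in Computing Research* 5 (1989).

[2] P. M. Aronow and P. Lopatto. Optimal central limit theorem for bounded random variables in high dimensions. arXiv:2609.07067 (2026).

[3] D. Bakry, I. Gentil and M. Ledoux. *Analysis and Geometry of Markov Diffusion Operators*. Springer (2014).

[4] E. Chattopadhyay, A. De and R. A. Servedio. Simple and efficient pseudorandom generators from Gaussian processes. *CCC* (2019).

[5] V. Chernozhukov, D. Chetverikov and K. Kato. Gaussian approximation of suprema of empirical processes. *Ann. Statist.* 42 (2014).

[6] V. Chernozhukov, D. Chetverikov, K. Kato and Y. Koike. Sharp high-dimensional Gaussian approximations over rectangles without covariance restrictions. arXiv:2611.21474 (2026).

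[7] A. De, S. Nadimpalli and R. A. Servedio. Gaussian approximation of convex sets by intersections of halfspaces. *FOCS* (2024).

[8] P. Gopalan, D. M. Kane and R. Meka. Pseudorandomness via the discrete Fourier transform. *SIAM J. Comput.* 47 (2018).

[9] P. Gopalan, R. O'Donnell, Y. Wu and D. Zuckerman. Fooling functions of halfspaces under product distributions. *CCC* (2010).

[10] E. Haramaty, C. H. Lee and E. Viola. Bounded independence plus noise fools products. *SIAM J. Comput.* 47 (2018).

[11] P. Harsha, A. Klivans and R. Meka. An invariance principle for polytopes. *J. ACM* 59 (2012).

[12] J. Håstad. Almost optimal lower bounds for small depth circuits. *STOC* (1986).

[13] D. M. Kane. A polylogarithmic PRG for degree 2 threshold functions in the Gaussian setting. *CCC* (2015).

[14] S. Karlin, F. Proschan and R. E. Barlow. Moment inequalities of Pólya frequency functions. *Pacific J. Math.* 11 (1961).

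[15] A. Klivans, R. O'Donnell and R. A. Servedio. Learning geometric concepts via Gaussian surface area. *FOCS* (2008).

[16] P. Kothari and R. Meka. Almost optimal pseudorandom generators for spherical caps. *STOC* (2015).

[17] M. E. Lopes and R. Masini. High-dimensional Gaussian and bootstrap approximation: near $1/\sqrt n$ rates with general covariance. arXiv:2611.17923 (2026).

[18] L. Lovász and S. Vempala. The geometry of logconcave functions and sampling algorithms. *Random Structures Algorithms* 30 (2007).

[19] R. Meka. A polynomial time approximation scheme for computing the supremum of Gaussian processes. *Ann. Appl. Probab.* 25 (2015).

[20] F. Nazarov. On the maximal perimeter of a convex set in $\mathbb R^n$ with respect to a Gaussian measure. *Lecture Notes in Math.* 1807 (2003).

[21] N. Nisan. Pseudorandom generators for space-bounded computation. *Combinatorica* 12 (1992).

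[22] R. O'Donnell, R. A. Servedio and L.-Y. Tan. Fooling polytopes. *J. ACM* 69 (2022).

[23] R. A. Servedio and L.-Y. Tan. Fooling intersections of low-weight halfspaces. *FOCS* (2017).
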